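\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\sh}{\mathsf h}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Cutoff profile for Potts Glauber dynamics]{The cutoff profile of Potts Glauber dynamics\\ up to the critical point}
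\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider heat-bath Glauber dynamics for the ferromagnetic $q$-state Potts model on $\Lambda_n=(\mathbb Z/n\mathbb Z)^d$, with $d,q\ge2$. For every $\beta<\beta_c(d,q)$ we show that the worst-case total-variation distance at time
\[
\frac1{2\lambda}\log|\Lambda_n|+s
\]
converges to $\erf(\frac12\sqrt{\mathfrak a}\,e^{-\lambda s})$, where $\lambda$ is the infinite-volume spectral gap and $\mathfrak a\in(0,\infty)$. This gives cutoff with a bounded window and determines the mixing time up to $o(1)$. The range of $\beta$ is optimal. Sly and Yang had located the mixing time up to $O(1)$ for sufficiently small $\beta$.

The proof uses no coalescing coupling of the dynamics. It rests on an entropy inequality obtained by cutting the torus along Fortuin--Kasteleyn clusters, which also yields a uniform logarithmic Sobolev inequality for all $\beta<\beta_c$, and on a non-perturbative proof that a slowest eigenfunction is a sum of quasi-local terms.
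\end{abstract}
\maketitle

\section{Introduction}

\subsection{Cutoff in the whole high-temperature phase}
Glauber dynamics on a large torus is expected to exhibit cutoff at every temperature above the critical one. For the Ising model this is a theorem of Lubetzky and Sly \cite{LS16}, whose proof relies on monotonicity. Potts dynamics with $q\ge3$ colors is not monotone. Sly and Yang \cite{SY} recently overcame this for $\beta$ below a small constant $\beta_0(d,q)$. They showed that the mixing time is $\frac1{2\mathfrak r}\log|\Lambda_n|+O(1)$, where $\mathfrak r$ is the decay rate of the color bias at one site. Their argument needs the update histories to be dominated by a very subcritical branching process.

Here we remove the smallness assumption. We also find the limit of the distance to equilibrium inside the cutoff window, which to our knowledge is new even for the Ising model on the torus.

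\subsection{Main results}
Fix $d,q\ge2$ and $\beta>0$. The Potts measure on $[q]^{\Lambda_n}$ is
\[
\mu_n(\sigma)\propto\exp\Big(\beta\sum_{\{u,v\}:\,u\sim v}\one\{\sigma_u=\sigma_v\}\Big).
\]
In the dynamics, each spin is resampled at rate $1$ from its conditional law given the others. Let $\nu^x_t$ be the law at time $t$ started from $x$, and put
\[
d_n(t):=\max_x\|\nu^x_t-\mu_n\|_{\TV},\qquad \tmix(\varepsilon):=\inf\{t:d_n(t)\le\varepsilon\}.
\]
Let $\beta_c=\beta_c(d,q)$ be the critical point on $\mathbb Z^d$. For $\beta<\beta_c$ there is a unique Gibbs measure $\mu_\infty$, and the infinite-volume spectral gap is
\begin{equation}\label{eq:gap}
\lambda:=\inf_f\frac{\sum_{v\in\mathbb Z^d}\mu_\infty[\Var_vf]}{\Var_{\mu_\infty}f}.
\end{equation}
The infimum is over non-constant functions of finitely many spins, and $\Var_v$ is the conditional variance given all spins except $\sigma_v$. We write $H(\cdot\,|\,\cdot)$ for relative entropy and $\erf(y)=\frac2{\sqrt\pi}\int_0^ye^{-z^2}dz$.

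\begin{thm}[Cutoff and limit profile]\label{thm:main}
Let $0<\beta<\beta_c$. Then $\lambda\in(0,1)$, and there is $\mathfrak a=\mathfrak a(d,q,\beta)\in(0,\infty)$ such that, with $t_\star:=\frac1{2\lambda}\log|\Lambda_n|$, for every $s\in\mathbb R$,
\[
\lim_{n\to\infty}d_n(t_\star+s)=\erf\Big(\frac{\sqrt{\mathfrak a}}2\,e^{-\lambda s}\Big),
\qquad
\lim_{n\to\infty}\max_xH(\nu^x_{t_\star+s}\,|\,\mu_n)=\mathfrak a\,e^{-2\lambda s}.
\]
In particular, for every $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)=\frac1{2\lambda}\log|\Lambda_n|+\frac1\lambda\log\frac{\sqrt{\mathfrak a}}{2\erf^{-1}(\varepsilon)}+o(1).
\]
\end{thm}

The first step of the proof is a functional inequality. For $V\subset\Lambda_n$, let $\mu^V$ be the Potts measure on the subgraph induced by $V$, with free boundary conditions. Thus $\mu^{\Lambda_n}=\mu_n$.

\begin{thm}[Logarithmic Sobolev inequality]\label{thm:LSI}
Let $0<\beta<\beta_c$. There is $\gamma=\gamma(d,q,\beta)<\infty$ such that for all $n$, all $V\subset\Lambda_n$ and all $f:[q]^V\to\mathbb R$,
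\[
\Ent_{\mu^V}(f^2)\le\gamma\sum_{v\in V}\mu^V[\Var_vf].
\]
\end{thm}

Finally, a short argument of a standard kind shows that Theorem~\ref{thm:main} covers every temperature at which mixing takes logarithmic time.

\begin{prop}[Optimality of the range]\label{prop:opt}
If $\beta\ge\beta_c$, then $\tmix(1/4)\ge cn/\log n$ for some $c>0$ and all large $n$.
\end{prop}

Comparing Theorem~\ref{thm:main} with \cite[Theorem~1.1]{SY} shows that $\mathfrak r=\lambda$ in the regime of that paper. For $q\ge3$ and larger $\beta$, we do not prove that the one-site color bias decays at rate exactly $\lambda$. Nor do we identify the worst initial state or address the extremality conjecture of \cite{SY}. The constant $\mathfrak a$ is obtained as a limit (Proposition~\ref{prop:density}), not in closed form.

\subsection{Background and related work}
Lubetzky and Sly \cite{LS13} proved cutoff for the Ising model under strong spatial mixing, with an $O(\log\log n)$ window and with leading order governed by the infinite-volume gap. They compare the dynamics with a product chain on small blocks, an idea that we also use. Their method gives the same window for the Potts model at small $\beta$ \cite{LS14}. Information percolation gave a bounded window for the Ising model at all $\beta<\beta_c$ \cite{LS16}, and for the Potts model at small $\beta$ \cite{SY}. The latter is the work closest to ours. Pedrotti and Salez \cite{PS} obtain a bounded window, without its location, from a Poincar\'e inequality for all the laws $\nu_t^x$, which they deduce from positive curvature. In the mean-field Ising model, the limit profile was found in \cite{KP}.

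Logarithmic Sobolev inequalities are classical under strong spatial mixing \cite{SZ,Mar}. On the torus they were therefore known for all $\beta<\beta_c$ when $d=2$ \cite{BDC,Ale,MOS}, and they are also known when $q=2$ \cite{DSS,BD}. For the Potts model in higher dimensions, strong spatial mixing is expected to fail at some $\beta<\beta_c$; see the discussion in \cite{YK}. In that paper Yin and Khemani prove a uniform spectral gap on the torus for all $\beta<\beta_c$, which gives a polynomial bound on the mixing time. Theorem~\ref{thm:LSI} strengthens their result for the Potts model, by a different method. The hypothesis $\beta<\beta_c$ enters our proofs only through the sharpness theorem of Duminil-Copin, Raoufi and Tassion \cite{DRT}.

\subsection{Proof idea}
Conditioning on the spins in a set $A$ may leave a boundary condition under which mixing is slow. If we also reveal the Fortuin--Kasteleyn clusters of $A$, what remains is a Potts model with free boundary. We stop this exploration at distance $w$ from $A$ and pay for the clusters that get that far with the Dirichlet form. The result is a \emph{cutting inequality}: up to a small error, the entropy that cannot be seen within distance $w$ of $A$ is bounded by the Dirichlet form outside $A$. With $A$ a pair of hyperplanes, it gives Theorem~\ref{thm:LSI} by a recursion on boxes of the type in \cite{Mar,Ces,DPP}.

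With $A$ a union of cubes separated by thin corridors, the same inequality shows that the corridors carry almost none of the entropy of $\nu_t^x$. The cubes are nearly independent, which explains the Gaussian profile. In one cube the entropy is nearly half the $\chi^2$-distance, which contracts at rate $2\lambda$. Hence $e^{2\lambda t}$ times the worst-case entropy per site is almost decreasing in $t$, and has a limit $\mathfrak a\ge0$.

It remains to show that $\mathfrak a>0$, since otherwise cutoff would occur well before $t_\star$. Two distant excitations decay at rate $2\lambda$, so an eigenfunction with eigenvalue $\lambda$ can hardly contain two of them. This forces it to be a sum of quasi-local terms. Such a sum exceeds its standard deviation by a factor of order $|\Lambda_n|^{1/2}$ at some configuration, which gives the lower bound. The argument is modeled on the decay of bound states below a scattering threshold \cite{Agm}. A one-particle description of the bottom of the spectrum was obtained perturbatively, for the Ising model at small $\beta$, by Minlos \cite{Min}.

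\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the standard inputs. Section~\ref{sec:cut} proves the cutting inequality and Theorem~\ref{thm:LSI}. Section~\ref{sec:eigen} studies the slowest eigenfunction. Theorem~\ref{thm:main} is proved in Section~\ref{sec:profile} and Proposition~\ref{prop:opt} in Section~\ref{sec:opt}. Appendix~\ref{sec:app} proves three auxiliary lemmas.

\section{Model, dynamics, and cluster representation}\label{sec:prelim}

Except in Section~\ref{sec:opt}, we fix $0<\beta<\beta_c$. The constants $c,C>0$ depend only on $d,q,\beta$ and may change from line to line.

\subsection{Notation}
Let $n\ge3$, $\Lambda=\Lambda_n$, $N=n^d$ and $\mu=\mu_n$. Distances are in $\ell^\infty$. For $S\subset\Lambda$ put $S^r:=\{v:\dist(v,S)\le r\}$ and $\partial S:=S^1\setminus S$. Let $B(v,r):=\{v\}^r$ and $B_r:=B(o,r)$, where $o$ is the origin. A function \emph{lives on} $S$ if it depends only on $\sigma_S$. The marginal of a measure $\nu$ on $S$ is $\nu_S$. Single-site conditional probabilities are bounded below, so
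\begin{equation}\label{eq:finite-energy}
\mu^V_S(a)\ge e^{-C|S|}\qquad\text{for all }S\subset V\text{ and }a\in[q]^S.
\end{equation}

\subsection{Glauber dynamics}
Norms are taken with respect to $\mu$, and $\|\cdot\|$ is the $L^2$ norm. Define the orthogonal projections
\[
\sE_Sf:=\mu(f\mid\sigma_{\Lambda\setminus S}),\qquad \sQ_S:=\mathrm{Id}-\sE_S,\qquad \nabla_v:=\sQ_{\{v\}}.
\]
The norm $\|\sQ_Sf\|$ increases with $S$. By the Markov property, $\sE_S$ and $\sE_{S'}$ commute when $\dist(S,S')\ge2$. The generator, semigroup and Dirichlet form are
\[
\cL=-\sum_v\nabla_v,\qquad P_t=e^{t\cL},\qquad \cE=\cE_\Lambda,\quad\text{where}\quad\cE_S(f):=\sum_{v\in S}\|\nabla_vf\|^2=\sum_{v\in S}\mu[\Var_vf].
\]
Let $\lambda_n$ be the spectral gap of $-\cL$. For $g=\one\{\sigma_o=1\}$ we have $\cE(g)=\Var g-\Var(\sE_og)<\Var g$. Hence $\lambda_n<1$, and likewise $\lambda<1$.

We realize the chain $(X_t)$ with independent rate-one Poisson clocks at the sites. Each ring carries an independent uniform variable that determines the new spin from the neighboring spins. We call these data the \emph{marks}. The following lemma holds for every $\beta$.

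\begin{lem}[Finite speed of propagation]\label{lem:speed}
Let $S\subset\Lambda$, $t>0$, and let $w\ge15dt$ be an integer. There is an event of probability at least $1-|\partial S|e^{-w}$, determined by the marks in $S^w\times[0,t]$, on which $X_t(S)$ equals a function $Y_S$ of those marks and of $X_0(S^w)$, whatever the other marks and initial spins are. In particular, if $g$ lives on $S$, then $P_tg$ is uniformly within $2|\partial S|e^{-w}\|g\|_\infty$ of a function living on $S^w$.
\end{lem}

\subsection{Clusters and spatial mixing}\label{sec:ES}
We use the Edwards--Sokal coupling and the comparison inequalities for random-cluster measures; see \cite{Gri}. Let $\sigma\sim\mu^V$, and let $(\zeta_e)$ be independent Bernoulli$(1-e^{-\beta})$ variables on the edges of $V$. An edge $e=uv$ is \emph{open} if $\zeta_e=1$ and $\sigma_u=\sigma_v$. Write $\mathbf P$ and $\mathbf E$ for the joint law and expectation.

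Given the spins on $F\subset V$, the edges not contained in $F$ follow the random-cluster measure with $F$ wired, conditioned on the decreasing event that no open path joins differently colored sites of $F$. By the FKG inequality they are dominated by the wired measure. Given the edges, the clusters not meeting $F$ have independent uniform colors.

Let $\theta_r$ be the probability that the origin is joined to the boundary of $[-r,r]^d$ under the wired random-cluster measure on that cube. For $\beta>\beta_c$ we have $\inf_r\theta_r>0$, while \cite[Theorem~1.2]{DRT} gives
\begin{equation}\label{eq:DRT}
\theta_r\le e^{-cr}\qquad\text{for }\beta<\beta_c.
\end{equation}
(It is stated there for graph-distance balls, and the version for cubes follows by monotonicity in the domain.) Let $\cA(v,r)$ be the event that an open path joins $v$ to a site at distance $r$. It is determined inside $B(v,r)$. By the domination above, for every $V$,
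\begin{equation}\label{eq:arm}
\mathbf P(\cA(v,r)\mid\sigma_F)\le\theta_r\qquad\text{if }F\cap B(v,r-1)=\varnothing\text{ and }2r+1<n.
\end{equation}
The next lemma is a form of Alexander's ratio weak mixing \cite{Ale}, uniform over subgraphs.

\begin{lem}[Ratio mixing]\label{lem:ratio}
If $S,S'\subset V\subset\Lambda$ and $\dist(S,S')\ge r\ge C\log(2+|S|)$, then for all $a\in[q]^S$ and $b\in[q]^{S'}$,
\[
\bigg|\frac{\mu^V_{S\cup S'}(a,b)}{\mu^V_S(a)\,\mu^V_{S'}(b)}-1\bigg|\le e^{-cr}.
\]
\end{lem}

We record two consequences. First, let $r\ge1$, and let each $g_v$ have mean zero and live on $B(v,r)$. Then $|\langle g_u,g_v\rangle|\le e^{-c\dist(u,v)}\|g_u\|\|g_v\|$ once $\dist(u,v)\ge Cr$, so
\begin{equation}\label{eq:sum}
\Big\|\sum_vg_v\Big\|^2\le Cr^d\sum_v\|g_v\|^2.
\end{equation}
Second, if $r\ge C\log(2+\ell)$ and $2(\ell+r)+3\le m,n\le\infty$, then
\begin{equation}\label{eq:volumes}
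(\mu_m)_{B_\ell}=(1+O(e^{-cr}))\,(\mu_n)_{B_\ell}\quad\text{pointwise}.
\end{equation}
Indeed, both sides are averages of the same conditional laws given $\sigma_{\partial B_{\ell+r}}$, and any two of these laws have ratio $1+O(e^{-cr})$.

\subsection{Entropy}
For a probability measure $\pi$ and $h\ge0$, let $\Ent_\pi h:=\pi(h\log h)-\pi(h)\log\pi(h)$, so that $H(h\pi\,|\,\pi)=\Ent_\pi h$ for a density $h$. We use the following facts from \cite{DSC} and \cite[Chapter~5]{BGL}. Poincar\'e and logarithmic Sobolev inequalities pass to product measures, with the largest of the constants of the factors. Pinsker's inequality reads $\|h-1\|_1^2\le2\Ent h$. For $f\ge0$ we have $\Var f\le\Ent(f^2)$. For real $f$, Rothaus' lemma gives
\begin{equation}\label{eq:Rothaus}
\Ent_\pi(f^2)\le\Ent_\pi\big((f-\pi f)^2\big)+2\Var_\pi f.
\end{equation}
Along the semigroup,
\begin{equation}\label{eq:dissipation}
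-\tfrac{d}{dt}\Ent(P_th)\ge4\,\cE\big(\sqrt{P_th}\big).
\end{equation}
Finally, if $\Ent(f^2)\le\gamma\cE(f)$ for all $f$, then $\lambda_n\ge2/\gamma$ and
\begin{equation}\label{eq:hyper}
\|P_t\|_{2\to p}\le1\qquad\text{for }2\le p\le1+e^{4t/\gamma}.
\end{equation}

\section{Cutting along clusters}\label{sec:cut}

Until Corollary~\ref{cor:cut}, we work on a set $V\subset\Lambda$. Norms, entropies, projections and Dirichlet forms refer to $\mu^V$, and sets are intersected with $V$. For $W\subset\Lambda$, let $\gamma(W)$ be the least $\gamma\ge1$ for which the inequality of Theorem~\ref{thm:LSI} holds on every subset of $W$. It is bounded in terms of $|W|$, since only finitely many irreducible chains are involved.

\subsection{The cost of a long open path}
A function can put substantial weight on a long open path only if it has Dirichlet energy nearby.

\begin{lem}\label{lem:arm}
For all $v\in V$, integers $w\ge1$ and $g:[q]^V\to\mathbb R$,
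\[
\mathbf E\big[g^2\one_{\cA(v,w)}\big]\le C\,\cE_{B(v,w/2)}(g)+Ce^{-cw}\|g\|^2.
\]
\end{lem}

\begin{proof}
By \eqref{eq:DRT}, fix an integer $K\ge1$ with
\begin{equation}\label{eq:K}
K^d\theta_K\le\varepsilon_0:=(4de)^{-4^d}.
\end{equation}
We may assume $8K\le w\le n/2$. Identify $B(v,w/2)$ with a subset of $\mathbb Z^d$, with $v=0$, and put $m:=\lfloor w/(8K)\rfloor$. To each $z\in\mathbb Z^d$ with $|z|_\infty<m$ attach the cell $Kz+[0,K)^d$ and the block $D_z:=Kz+[-K,2K)^d$, which lies in $B(v,w/2)$. Call $z$ \emph{bad} if $\cA(u,K)$ occurs for some $u$ in its cell. This event is determined inside $D_z$. By \eqref{eq:arm}, its probability given the spins outside $D_z$ is at most $\varepsilon_0$.

Split the points $z$ into $4^d$ classes according to $z\bmod4$, and let $\mathcal D_j$ be the union of the blocks of class $j$. Let $\cA_j$ be the event that some self-avoiding nearest-neighbor path of $m$ points, starting at $0$, contains at least $m/4^d$ bad points of class $j$. Every cell visited by an open path realizing $\cA(v,w)$ is bad. Erasing loops in the sequence of visited cells shows that $\cA(v,w)\subset\bigcup_j\cA_j$.

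Blocks of one class are disjoint and non-adjacent, so they are independent given the other spins. A union bound over paths and their subsets gives
\begin{equation}\label{eq:Peierls}
\mathbf P(\cA_j\mid\sigma_{V\setminus\mathcal D_j})\le(2d)^m2^m\varepsilon_0^{m/4^d}=e^{-m}.
\end{equation}
Writing $g=\sQ_{\mathcal D_j}g+\sE_{\mathcal D_j}g$, we get
\[
\mathbf E[g^2\one_{\cA_j}]\le2\|\sQ_{\mathcal D_j}g\|^2+2e^{-m}\|g\|^2.
\]
The conditional measure on $\mathcal D_j$ is a product over blocks of bounded size. Tensorizing their Poincar\'e inequalities gives $\|\sQ_{\mathcal D_j}g\|^2\le C\cE_{\mathcal D_j}(g)$. Now sum over $j$.
\end{proof}

\subsection{The cutting inequality}

\begin{prop}\label{prop:cut}
Let $A\subset V$, $D:=V\setminus A$ and $\bar\gamma:=\min\{\gamma(D),|D|\}$. For all integers $w\ge1$ and all $f:[q]^V\to\mathbb R$,
\begin{multline*}
\Ent(f^2)-\Ent\big(\mu^V(f^2\mid\sigma_{A^w})\big)\\
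\le\gamma(D)\big[\cE_D(f)+Cw^d\,\cE_{A^{2w}\cap D}(f)\big]+C\bar\gamma|D|e^{-cw}\|\sQ_Df\|^2.
\end{multline*}
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of sites joined to $A$ by an open path inside $A^w$, including $A$ itself. Put
\[
Y:=(\mathcal C,\sigma_{\mathcal C}),\qquad\Sigma:=\{u\in V:\dist(u,A)=w\},\qquad b:=|\mathcal C\cap\Sigma|.
\]
Since $Y$ is a function of $\sigma_{A^w}$ and $\zeta$, Jensen's inequality gives $\Ent(\mathbf E[f^2\mid Y])\le\Ent(\mu^V(f^2\mid\sigma_{A^w}))$. By the chain rule, it suffices to bound $\mathbf E[\Ent(f^2\mid Y)]$.

\smallskip\noindent\textbf{Step 1: the conditional law.}
Fix a value $y=(G,\xi)$ of $Y$ and let $U:=V\setminus G\subset D$. As a function of $\sigma$, the probability $\mathbf P(Y=y\mid\sigma)$ is a constant multiple of
\[
\one\{\sigma_G=\xi\}\prod_{u\in G,\ v\in A^w\setminus G,\ u\sim v}e^{-\beta\one\{\xi_u=\sigma_v\}}.
\]
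The product is the probability that the edges involved are closed. It cancels their interaction, so the conditional law of $\sigma_U$ is
\[
\mu_y(\sigma_U)\propto\mu^U(\sigma_U)\exp\Big(\beta\sum_{u\in G,\ v\in V\setminus A^w,\ u\sim v}\one\{\xi_u=\sigma_v\}\Big).
\]
Each $u$ in this sum lies in $\Sigma$, so there are at most $2db$ terms. Thus $\mu^U/\mu_y\le e^{2d\beta b}$, and the single-site conditional laws of $\mu_y$ and $\mu^U$ agree at all but at most $2db$ sites.

\smallskip\noindent\textbf{Step 2: an inequality for $\mu_y$.}
For probability measures $\nu$ and $\pi>0$ on $[q]^U$, set
\[
I_v(\nu|\pi):=\pi\big[\Var_v\sqrt{\nu/\pi}\,\big]=1-\sum_{\sigma_{U\setminus v}}\Big(\sum_{\sigma_v}\sqrt{\nu(\sigma)\,\pi(\sigma_v\mid\sigma_{U\setminus v})}\Big)^2,
\]
where the variance is taken under $\pi$. This number lies in $[0,1]$, and it depends on $\pi$ only through the conditional laws at $v$. By Step~1,
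\begin{align*}
H(\nu|\mu_y)\le H(\nu|\mu^U)+2d\beta b&\le\gamma(D)\sum_{v\in U}I_v(\nu|\mu^U)+2d\beta b\\
&\le\gamma(D)\sum_{v\in U}I_v(\nu|\mu_y)+C\gamma(D)b.
\end{align*}
We also have $H(\nu|\mu_y)\le\log(1/\min\mu_y)\le C|D|$, so the last term may be replaced by $C\bar\gamma b$. Let $\cE^y$ be the heat-bath Dirichlet form of $\mu_y$. Since $\cE^y(|\phi|)\le\cE^y(\phi)$, we have shown that every real $\phi$ satisfies
\[
\Ent_{\mu_y}(\phi^2)\le\gamma(D)\cE^y(\phi)+C\bar\gamma b\,\mu_y(\phi^2).
\]
Taking $\phi=f-\mu_yf$ and using \eqref{eq:Rothaus} gives, when $b\ge1$,
\begin{equation}\label{eq:muy}
\Ent_{\mu_y}(f^2)\le\gamma(D)\cE^y(f)+C\bar\gamma\,b\Var_{\mu_y}f.
\end{equation}
When $b=0$ we have $\mu_y=\mu^U$, and \eqref{eq:muy} holds by the definition of $\gamma(D)$.

\smallskip\noindent\textbf{Step 3: averaging.}
Further conditioning decreases the expected conditional variance, so
\[
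\mathbf E[\cE^Y(f)]=\sum_{v\in D}\mathbf E\big[\Var(f\mid Y,\sigma_{V\setminus v})\big]\le\cE_D(f).
\]
Let $g:=\sQ_Df$. The function $f-g$ lives on $A$ and is therefore determined by $Y$, as is $b$. Hence
\[
\mathbf E[b\Var(f\mid Y)]\le\mathbf E[bg^2]\le\sum_{u\in\Sigma}\mathbf E\big[g^2\one_{\cA(u,w)}\big].
\]
For $u\in\Sigma$, the ball $B(u,w/2)$ lies in $A^{2w}\cap D$, where $\nabla_vg=\nabla_vf$. By Lemma~\ref{lem:arm}, the last sum is at most $Cw^d\cE_{A^{2w}\cap D}(f)+C|D|e^{-cw}\|g\|^2$. Averaging \eqref{eq:muy} completes the proof.
\end{proof}

\subsection{The logarithmic Sobolev inequality}
We need an observation from \cite{Ces,DPP}. Let $h$ be a density and $h_S:=\mu^V(h\mid\sigma_S)$. If the left side in Lemma~\ref{lem:ratio} is at most $\varepsilon$ for all $a,b$, then
\begin{equation}\label{eq:Cesi}
\Ent h_S+\Ent h_{S'}\le(1+2\varepsilon)\Ent h_{S\cup S'}.
\end{equation}
Indeed, the left side of \eqref{eq:Cesi} equals $\mu^V[h_{S\cup S'}\log(h_Sh_{S'})]$. By Jensen's inequality this is at most $\Ent h_{S\cup S'}+\log\mu^V(h_Sh_{S'})$. By Pinsker's inequality,
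\[
\mu^V(h_Sh_{S'})-1\le\varepsilon\|h_S-1\|_1\|h_{S'}-1\|_1\le2\varepsilon\Ent h_{S\cup S'}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:LSI}]
A \emph{box} is a product of $d$ arcs of $\mathbb Z/n\mathbb Z$, the whole cycle being allowed. Let $\Gamma(L)<\infty$ be the supremum of $\gamma(W)$ over all $n$ and all boxes $W$ whose sides have at most $L$ sites.

Let $L$ be large and let $W$ be such a box, with $i$-th side consisting of $L'>3L/4$ sites labeled $1,\dots,L'$. Let $\gamma'$ be the maximum of $\gamma$ over the boxes obtained by shrinking this side to at most $3L/4$ sites. Put $w:=\lceil\log^2L\rceil$ and $k:=\lfloor L/(20w)\rfloor$. For $V\subset W$ and $1\le j\le k$, let
\[
A_j:=\big\{v\in V:\ v_i\in\{5wj,\ 5wj+\lfloor L'/2\rfloor\}\big\}.
\]
The set $V\setminus A_j$ is contained in a union of non-adjacent boxes of the kind just described. By tensorization, $\gamma(V\setminus A_j)\le\gamma'$.

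The sets $A_j$ are at mutual distance at least $5w$, so the sets $A_j^{2w}$ are disjoint. Let $f\ge0$. By Lemma~\ref{lem:ratio} and repeated use of \eqref{eq:Cesi},
\[
\sum_{j=1}^k\Ent\big(\mu^V(f^2\mid\sigma_{A_j^w})\big)\le(1+2e^{-cw})^k\Ent(f^2)\le2\Ent(f^2).
\]
Average Proposition~\ref{prop:cut} over $A=A_1,\dots,A_k$, using $\bar\gamma\le L^d$ and $\|\sQ_Df\|^2\le\Var f\le\Ent(f^2)$. This gives
\[
\Big(1-\frac2k-CL^{2d}e^{-cw}\Big)\Ent(f^2)\le\gamma'\Big(1+\frac{Cw^d}k\Big)\cE(f).
\]
A signed $f$ may be replaced by $|f|$. Hence $\gamma(W)\le(1+L^{-1/2})\gamma'$ once $L$ exceeds a constant. Treating the $d$ directions in turn yields $\Gamma(L)\le(1+L^{-1/2})^d\,\Gamma(3L/4)$. The product of these factors along a geometric sequence converges, so $\sup_L\Gamma(L)<\infty$.
\end{proof}

From now on $V=\Lambda$. By Theorem~\ref{thm:LSI}, $c\le\lambda_n\le1$.

\begin{cor}\label{cor:cut}
Let $w\ge1$ be an integer and $A,S\subset\Lambda$. For every probability measure $\nu=h\mu$ and every complex function $g$,
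\begin{align}
H(\nu|\mu)-H(\nu_{A^w}|\mu_{A^w})&\le Cw^d\,\cE_{\Lambda\setminus A}(\sqrt h)+CNe^{-cw},\label{eq:cut-ent}\\
\|\sQ_Sg\|^2&\le Cw^d\,\cE_{S^w}(g)+C|S^w|e^{-cw}\|\sQ_{S^w}g\|^2.\label{eq:cut-var}
\end{align}
\end{cor}

\begin{proof}
We now know that $\bar\gamma\le\gamma(D)\le C$ in Proposition~\ref{prop:cut}. Taking $f=\sqrt h$ gives \eqref{eq:cut-ent}. For \eqref{eq:cut-var} we may assume that $g$ is real. Take $A=\Lambda\setminus S^w$ and $f=1+\delta g$, and let $\delta\to0$. The left side in Proposition~\ref{prop:cut} is $2\delta^2\|\sQ_{\Lambda\setminus A^w}g\|^2+O(\delta^3)$, and $S\subset\Lambda\setminus A^w$.
\end{proof}

Theorem~\ref{thm:LSI} also has the following consequence, obtained by the hypercontractive argument familiar from \cite{SZ,Mar}. Its proof is in the appendix.

\begin{lem}[Local relaxation]\label{lem:smooth}
For every $a\ge1$ there is $C_a$ such that the following holds for all $n$ and $t\ge C_a$. If $g$ has mean zero and lives on a ball of radius at most $t^a$, then $\|P_tg\|_\infty\le t^{C_a}e^{-\lambda_nt}\|g\|_1$.
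\end{lem}

\section{The slowest eigenfunction}\label{sec:eigen}

Translations commute with each other and with $\cL$. We can therefore fix a complex function $f$ which is an eigenvector of every translation and satisfies
\[
\cL f=-\lambda_nf,\qquad\|f\|^2=N.
\]
Then $\mu(f)=0$. Since $\|\nabla_vf\|$ does not depend on $v$, we have $\|\nabla_vf\|^2=\lambda_n$. Moreover,
\begin{equation}\label{eq:apriori}
\|\sQ_{B_r}f\|\le Cr^d\qquad\text{for all integers }r\ge1.
\end{equation}
To see this, let $a(r):=r^{-2d}\|\sQ_{B_r}f\|^2\le N$. By \eqref{eq:cut-var} with $w=r$, we have $a(r)\le C+Cr^de^{-cr}a(2r)$. For a large constant $r_0$ this gives $\sup_{r\ge r_0}a(r)\le C+\frac12\sup_{r\ge r_0}a(r)$. Smaller $r$ follow by monotonicity.

\subsection{Two distant excitations}

\begin{lem}\label{lem:two}
Let $r$ exceed a large constant and let $n>2r+1$. If $U\subset B_{r/3}$ and $W\subset\Lambda\setminus B_{2r/3}$, then
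\[
\|\sQ_U\sQ_WP_1\|_{2\to2}\le e^{-3\lambda_n/2}.
\]
\end{lem}

\begin{proof}
Here $o(1)$ refers to $r\to\infty$, uniformly in everything else. The operator $\sT:=\sQ_U\sQ_W$ is an orthogonal projection. By taking adjoints, it suffices to bound the norm of $\phi:=P_1g$ when $g=\sT g$ and $\|g\|=1$. By the spectral theorem, $\|\phi\|\le1$ and $\cE(\phi)\le1$.

Let $w:=\lceil\log^2r\rceil$. The region $B_{2r/3}\setminus B_{r/3}$ contains $cr/w$ disjoint annuli of the form $B_{a+4w}\setminus B_{a-w}$. Choose one that contributes at most $Cw/r$ to $\cE(\phi)$, and put $S:=B_{a+3w}\setminus B_a$. By \eqref{eq:cut-var}, $\|\sQ_S\phi\|=o(1)$. The function $\phi':=\sE_S\phi$ lives on $I\cup O$, where $I:=B_a$ and $O:=\Lambda\setminus B_{a+3w}$. The sets $I^w$ and $O^w$ are at distance more than $w$, so Lemma~\ref{lem:ratio} gives
\begin{equation}\label{eq:IO}
\mu_{I^w\cup O^w}=(1+o(1))\,\mu_{I^w}\otimes\mu_{O^w}\quad\text{pointwise}.
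\end{equation}

For $J\in\{I,O\}$ and $\psi$ living on $J$, let $K_J\psi:=\mu(P_1\psi\mid\sigma_{J^w})$. This is a Markov kernel from $[q]^{J^w}$ to $[q]^J$ with $\mu_{J^w}K_J=\mu_J$. The centered operator $K_J^0\psi:=K_J\psi-\mu(\psi)$ has norm at most $e^{-\lambda_n}$ from $L^2(\mu_J)$ to $L^2(\mu_{J^w})$.

Start the chain from any $x$. Since $|\partial I|,|\partial O|\le Cr^d$, Lemma~\ref{lem:speed} shows that $(X_1(I),X_1(O))$ agrees with the independent pair $(Y_I,Y_O)$ with probability $1-o(1)$. The law of $Y_J$ depends only on $x_{J^w}$, so it is within $o(1)$ of $K_J(x_{J^w},\cdot)$ in total variation. Thus $P_1-K_I\otimes K_O$, acting on functions that live on $I\cup O$, has $L^\infty$ operator norm $o(1)$. By \eqref{eq:IO}, its $L^1$ operator norm is at most $2+o(1)$. By the Riesz--Thorin theorem, its $L^2$ operator norm is $o(1)$.

The projection $\sT$ annihilates functions living on $I^w$, which misses $W$. It also annihilates functions living on $O^w$, which misses $U$. Therefore $\sT(K_I\otimes K_O)\phi'=\sT(K^0_I\otimes K^0_O)\phi'$. By \eqref{eq:IO}, this has norm at most $(e^{-2\lambda_n}+o(1))\|\phi'\|$. Altogether,
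\[
\|\phi\|^2=\langle g,\sT P_1\phi\rangle\le e^{-2\lambda_n}\|\phi\|+o(1).
\]
Hence $\|\phi\|\le e^{-2\lambda_n}+o(1)$, which suffices because $c\le\lambda_n\le1$.
\end{proof}

\subsection{Quasi-locality}
From now on $\eta_r$ denotes a quantity bounded by $Ce^{-c\sqrt r}$.

\begin{prop}\label{prop:local}
For all $n$, $v\in\Lambda$ and integers $r\ge1$,
\[
\|\nabla_vf-\mu(\nabla_vf\mid\sigma_{B(v,r)})\|\le\eta_r.
\]
\end{prop}

\begin{proof}
We may assume that $v=o$, that $r$ is large, and that $B_r\ne\Lambda$. First note that if $\phi$ lives on $S$, $j\ge15d$ and $U\cap S^j=\varnothing$, then
\begin{equation}\label{eq:leak}
\|\sQ_UP_1\phi\|\le3|\partial S|^{1/2}e^{-j/2}\|\phi\|.
\end{equation}
Indeed, on such functions $\sQ_UP_1$ has $L^\infty$ norm at most $4|\partial S|e^{-j}$ by Lemma~\ref{lem:speed}, and $L^1$ norm at most $2$, so Riesz--Thorin applies.

For integers $0\le s\le r/3$, let
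\[
W_s:=\Lambda\setminus B_{r-s},\qquad\sT_s:=\sQ_{B_s}\sQ_{W_s},\qquad b(s):=\|\sT_sf\|.
\]
We must bound $b(0)$. Let $k:=\lceil\sqrt r\rceil$ and $s+k\le r/3$. Since $\mu(f)=0$,
\[
f=\sT_{s+k}f+\sE_{W_{s+k}}\sQ_{B_{s+k}}f+\sum_{j\ge k}\big(\sE_{B_{s+j}}-\sE_{B_{s+j+1}}\big)f.
\]
The second term lives on $B_{r-s-k}$ and has norm at most $Cr^d$, by \eqref{eq:apriori}. The $j$-th summand lives on $\Lambda\setminus B_{s+j}$ and has norm at most $\|\sQ_{B_{s+j+1}}f\|\le C(r+j)^d$.

Apply $e^{\lambda_n}\sT_sP_1$, which sends $f$ to $\sT_sf$. Bound the first term by Lemma~\ref{lem:two}, the second by \eqref{eq:leak} with $U=W_s$, and the summands by \eqref{eq:leak} with $U=B_s$. We obtain
\[
b(s)\le e^{-\lambda_n/2}b(s+k)+C\sum_{j\ge k}(r+j)^{2d}e^{-j/2}\le e^{-\lambda_n/2}b(s+k)+Ce^{-k/3}.
\]
Iterate $\lfloor r/(3k)\rfloor$ times from $s=0$, and use $b(s)\le Cr^d$ at the end.
\end{proof}

Put $\psi_v:=\lambda_n^{-1}\nabla_vf$. The eigenvalue equation says exactly that $f=\sum_v\psi_v$. Define the truncations
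\[
\psi_{v,r}:=\mu(\psi_v\mid\sigma_{B(v,r)}),\qquad f_{S,r}:=\sum_{v\in S}\psi_{v,r},\qquad f_r:=f_{\Lambda,r}.
\]
All of these have mean zero, and $\|\psi_v-\psi_{v,r}\|\le\eta_r$.

\begin{lem}\label{lem:trunc}
For all $n$, $r\ge1$, $S\subset\Lambda$ and $u\in\Lambda$:
\begin{enumerate}
\item[(a)] $\|f_{S,r}\|\le C|S|^{1/2}$.
\item[(b)] $\|\nabla_u(f-f_r)\|\le\eta_r$.
\item[(c)] $(\cL+\lambda_n)f_r=\sum_u\delta_{u,r}$, where $\delta_{u,r}:=\lambda_n\psi_{u,r}-\nabla_uf_r$ has mean zero, lives on $B(u,2r+1)$, and satisfies $\|\delta_{u,r}\|\le\eta_r$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:sum}, $\|f_{S,1}\|\le C|S|^{1/2}$ and $\|f_{S,j+1}-f_{S,j}\|\le j^{d/2}\eta_j|S|^{1/2}$. Summing over $j$ gives (a).

For (b), consider $\nabla_u(\psi_v-\psi_{v,r})$ and let $j:=\dist(u,v)$. If $j\le r$, its norm is at most $\eta_r$. If $j>r$, it equals $\nabla_u(\psi_v-\psi_{v,j-1})$ and has norm at most $\eta_{j-1}$. Now sum over $v$.

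The support in (c) is read off from the definition. The norm bound follows from $\delta_{u,r}=\lambda_n(\psi_{u,r}-\psi_u)+\nabla_u(f-f_r)$.
\end{proof}

\subsection{Convergence of the spectral gap}

\begin{prop}\label{prop:gap}
We have $|\lambda_n-\lambda|\le Cn^{-1/3}$. In particular, $\lambda>0$.
\end{prop}

\begin{proof}
Let $\ell$ be a large integer, $n\ge8\ell$, $r:=\lceil\log^3\ell\rceil$ and $F:=f_{B_\ell,r}$. For $u\in B_{\ell-r}$ we have $\nabla_uF=\nabla_uf_r$, so Lemma~\ref{lem:trunc}(b) gives $\cE(F)\ge c\ell^d$. In the sum
\[
(\cL+\lambda_n)F=\sum_u\big(\lambda_n\psi_{u,r}\one\{u\in B_\ell\}-\nabla_uF\big),
\]
the $u$-th term has mean zero and lives on $B(u,2r+1)$. It equals $\delta_{u,r}$ for $u\in B_{\ell-r}$ and vanishes for $u\notin B_{\ell+r}$. The remaining $O(r\ell^{d-1})$ terms have norm at most $Cr^d$. By \eqref{eq:sum}, $\|(\cL+\lambda_n)F\|^2\le\ell^{d-2/3}$. With Lemma~\ref{lem:trunc}(a), this gives
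\[
c\ell^d\le\cE(F)\le\lambda_n\|F\|^2+C\ell^{d-1/3}.
\]
Hence $\Var F\ge c\ell^d$ and $\cE(F)/\Var F\le\lambda_n+C\ell^{-1/3}$. The last bound also holds for the real part or for the imaginary part of $F$.

The functions $F$ and $\nabla_uF$ live on $B_{2\ell}$. Regard $F$ as a function on $\Lambda_m$ with $m\ge8\ell$, or on $\mathbb Z^d$. By \eqref{eq:volumes}, its Rayleigh quotient changes by a factor $1+O(e^{-c\ell})$. Thus
\[
\max\{\lambda_m,\lambda\}\le\lambda_n+C\ell^{-1/3}\qquad\text{for all }m,n\ge8\ell.
\]
So $\lambda_n$ converges at rate $n^{-1/3}$ to a limit which is at least $\lambda$. Conversely, moving any test function in \eqref{eq:gap} to $\Lambda_n$ and using \eqref{eq:volumes} shows that the limit is at most $\lambda$.
\end{proof}

\subsection{A lower bound without polynomial loss}
For $S\subset\Lambda$, let $h^x_{t,S}$ be the density of $(\nu_t^x)_S$ with respect to $\mu_S$. Put
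\[
\chi_n(\ell,t):=\max_x\|h^x_{t,B_\ell}-1\|^2.
\]

\begin{prop}\label{prop:lower}
If the integers $n$ and $k$ exceed a large constant and $2k^4\le\ell<n/2$, then
\[
\chi_n(\ell,k)\ge c\,\ell^de^{-2\lambda_nk}.
\]
\end{prop}

\begin{proof}
Let $G_k:=e^{\lambda_nk}P_kf_{k^4}$. The main point is to show that $\|G_k\|_\infty\ge cN$ uniformly in $k$.

\smallskip\noindent\textbf{Step 1: the increments are summable.}
We have
\[
G_{k+1}-G_k=e^{\lambda_n(k+1)}P_{k+1}\big(f_{(k+1)^4}-f_{k^4}\big)+\int_k^{k+1}e^{\lambda_nt}P_t(\cL+\lambda_n)f_{k^4}\,dt.
\]
By Proposition~\ref{prop:local} and Lemma~\ref{lem:trunc}(c), each of $f_{(k+1)^4}-f_{k^4}$ and $(\cL+\lambda_n)f_{k^4}$ is a sum of $N$ mean-zero functions. These live on balls of radius $k^5$ and have norm at most $Ce^{-ck^2}$. Lemma~\ref{lem:smooth} gives, for large $k$ and all $n$,
\begin{equation}\label{eq:increments}
\|G_{k+1}-G_k\|_\infty\le Ne^{-ck^2}.
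\end{equation}

\smallskip\noindent\textbf{Step 2: a bound with polynomial loss.}
Let $k$ be large, $r:=k^4$, $w:=k^{4d+1}$ and $n>8w$. The function $G_k-f=e^{\lambda_nk}P_k(f_r-f)$ transforms under translations in the same way as $f$. By the spectral theorem and Lemma~\ref{lem:trunc}(b), for every $u$,
\[
\|\nabla_u(G_k-f)\|^2=N^{-1}\cE(G_k-f)\le N^{-1}\cE(f_r-f)\le\eta_r^2.
\]
Hence $\|\nabla_uG_k\|\ge c$.

By \eqref{eq:finite-energy}, $\|\psi_{v,r}\|_\infty\le e^{Cr^d}$. For each $j\ge w$, Lemma~\ref{lem:speed} therefore provides a function $\phi_{v,j}$ living on $B(v,r+j)$ with $\|e^{\lambda_nk}P_k\psi_{v,r}-\phi_{v,j}\|_\infty\le e^{-j/2}$. Let $\tilde G:=\sum_v\phi_{v,w}$. Then $\|G_k-\tilde G\|_\infty\le Ne^{-w/2}$. Arguing as in Lemma~\ref{lem:trunc}(b), we also get $\|\nabla_u(G_k-\tilde G)\|\le C\sum_{j\ge w}j^de^{-j/2}$. So $\|\nabla_u\tilde G\|\ge c$ for every $u$.

Consequently, for each $u$ there are two configurations, differing only at $u$, between which $\tilde G$ changes by some $z_u\in\mathbb C$ with $|z_u|\ge c$. This change depends only on the spins in $B(u,4w)$. Choose a set $Z$ of at least $cN/w^d$ sites for which these balls are disjoint. The changes at the sites of $Z$ can be made independently of one another, and they add. So the real part or the imaginary part of $\tilde G$ has oscillation at least $\frac12\sum_{u\in Z}|z_u|$. It follows that
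\begin{equation}\label{eq:crude}
\|G_k\|_\infty\ge Nk^{-C}.
\end{equation}

\smallskip\noindent\textbf{Step 3: conclusion.}
Fix a constant $k_1$ so large that the right side of \eqref{eq:crude} at $k_1$ is at least twice the sum of the right sides of \eqref{eq:increments} over $k\ge k_1$. Then $\|G_k\|_\infty\ge cN$ for all $k\ge k_1$ and all $n>8k_1^{4d+1}$.

With $r=k^4$, write $f_r=|B_{\ell-r}|^{-1}\sum_{z\in\Lambda}f_{B(z,\ell-r),r}$. The $z$-th summand has mean zero, lives on $B(z,\ell)$, and has norm at most $C\ell^{d/2}$ by Lemma~\ref{lem:trunc}(a). By Cauchy--Schwarz, its expectation under $\nu_k^x$ has modulus at most $C\ell^{d/2}\chi_n(\ell,k)^{1/2}$. Therefore
\[
cN\le\|G_k\|_\infty\le CNe^{\lambda_nk}\ell^{-d/2}\chi_n(\ell,k)^{1/2}.\qedhere
\]
\end{proof}

\section{Cutoff and its profile}\label{sec:profile}

Throughout this section $t$ exceeds a large constant, and
\[
w:=\lceil t^2\rceil,\qquad\ell:=\lceil t^{2d+7}\rceil,\qquad\epsilon_t:=e^{-5\lambda t/2}.
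\]
Call $n$ \emph{$t$-large} if $n\ge t^{4d+14}$. For such $n$, Proposition~\ref{prop:gap} gives $|\lambda_n-\lambda|\le t^{-3}$. Write
\[
H_S(x,t):=H\big((\nu^x_t)_S\,|\,\mu_S\big),\qquad H(x,t):=H_\Lambda(x,t),\qquad\sh_n(t):=N^{-1}\max_xH(x,t).
\]
Both $H(x,t)$ and $\|\nu_t^x-\mu\|_\TV$ are non-increasing in $t$.

\subsection{Reduction to independent cubes}
Let $n$ be $t$-large, $r\in\{\ell,\ell+w\}$ and $L:=2(r+w)+1$. An \emph{$r$-grid} is any translate of the family of cubes $B(Lz,r)$ with $z\in\{0,\dots,\lfloor n/L\rfloor-1\}^d$. The $w$-neighborhoods of these cubes are disjoint. The concentric cubes of radius $r-w$ cover all but a fraction $O(w/\ell)$ of $\Lambda$.

\begin{lem}[Cubes]\label{lem:cubes}
Let $n$ be $t$-large and $\tau\in[t,t+2]$, and let $(Q_i)$ be an $r$-grid with union $S$. For every $x$:
\begin{enumerate}
\item[(a)] $\|h^x_{\tau,Q_i}-1\|_\infty\le t^Ce^{-\lambda t}$ for all $i$.
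\item[(b)] Each of $(\nu^x_\tau)_S$ and $\mu_S$ is within $N\epsilon_t$, in total variation, of the product of its marginals on the cubes.
\item[(c)] $\big|H_S(x,\tau)-\frac12\sum_i\|h^x_{\tau,Q_i}-1\|^2\big|\le N\epsilon_t$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply Lemma~\ref{lem:smooth} to $g=\one\{\sigma_{Q_i}=a\}/\mu_{Q_i}(a)-1$, which has $\|g\|_1\le2$.

By Lemma~\ref{lem:ratio}, applied to one cube at a time, $\mu_S$ is within $Ne^{-cw}$ of $\bigotimes_i\mu_{Q_i}$ in total variation, and $|\log(\mu_S/\bigotimes_i\mu_{Q_i})|\le Ne^{-cw}$. By Lemma~\ref{lem:speed}, each $Z_i:=X_\tau(Q_i)$ differs with probability at most $e^{-w/2}$ from a variable $Y_i$, and the $Y_i$ are independent. This proves (b).

Write $\mathsf S$ for Shannon entropy. The bound on the logarithm gives
\[
H_S(x,\tau)=\sum_iH_{Q_i}(x,\tau)+\Big[\sum_i\mathsf S(Z_i)-\mathsf S\big((Z_i)_i\big)\Big]+O(Ne^{-cw}).
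\]
The bracket is nonnegative. Since the $Y_i$ are independent, it is at most $\sum_i[\mathsf S(Z_i\mid Y_i)+\mathsf S(Y_i\mid Z_i)]$. By Fano's inequality this is at most $Ne^{-cw}$. Finally, (a) and Taylor's formula give
\[
H_{Q_i}(x,\tau)=\tfrac12\|h^x_{\tau,Q_i}-1\|^2+O(t^Ce^{-3\lambda t}),
\]
and (c) follows.
\end{proof}

\begin{lem}[Corridors]\label{lem:corridors}
Let $n$ be $t$-large, and let $J\subset[t,t+2]$ be an interval of length $t^{-2}$. For every $x$ there are $\tau\in J$ and an $\ell$-grid, with union $S$, such that
\[
0\le H(x,\tau)-H_S(x,\tau)\le t^{-2}H(x,t)+N\epsilon_t.
\]
\end{lem}

\begin{proof}
By \eqref{eq:dissipation}, there is $\tau\in J$ for which $h:=d\nu^x_\tau/d\mu$ satisfies $\cE(\sqrt h)\le t^2H(x,t)$. For an $\ell$-grid, let $A$ be the union of the concentric cubes of radius $\ell-w$, so that $A^w=S$. Averaging over translations, we find a grid with $\cE_{\Lambda\setminus A}(\sqrt h)\le C(w/\ell)\cE(\sqrt h)$. Now apply \eqref{eq:cut-ent}, noting that $Cw^{d+1}t^2/\ell\le t^{-2}$.
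\end{proof}

\subsection{The entropy per site}

\begin{prop}\label{prop:density}
There is $\mathfrak a\in(0,\infty)$ such that $e^{2\lambda t}\sh_n(t)\to\mathfrak a$ as $t\to\infty$, uniformly over $t$-large $n$.
\end{prop}

\begin{proof}
Let $m$ and $n$ be $t$-large and let $s\in[1,2]$. We compare $\sh_n(t+s)$ with $\sh_m(t)$.

\smallskip\noindent\textbf{Step 1: from the torus to a cube.}
Take $x$ maximizing $H(x,t+s)$. Lemmas~\ref{lem:corridors} and~\ref{lem:cubes}(c) give $\tau\in[t+s-t^{-2},t+s]$ with
\begin{equation}\label{eq:step1}
\sh_n(t+s)\le\frac{\chi_n(\ell,\tau)}{2|B_\ell|}+t^{-2}\sh_n(t)+2\epsilon_t.
\end{equation}

\smallskip\noindent\textbf{Step 2: contraction in a cube.}
For any $x$, let $g:=h^x_{\tau,B_\ell}-1$ and $g':=\mu(P_{\tau-t}g\mid\sigma_{B_{\ell+w}})$. Both have mean zero, and $\|g'\|\le e^{-\lambda_n(\tau-t)}\|g\|$. Since $\|g\|_\infty\le1$ by Lemma~\ref{lem:cubes}(a), Lemma~\ref{lem:speed} gives $\|P_{\tau-t}g-g'\|_\infty\le\epsilon_t/2$. Hence
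\[
\|g\|^2=\nu^x_\tau(g)\le\nu^x_t(g')+\tfrac12\epsilon_t\le\chi_n(\ell+w,t)^{1/2}e^{-\lambda_n(\tau-t)}\|g\|+\tfrac12\epsilon_t.
\]
Using $ab\le(a^2+b^2)/2$ and maximizing over $x$, we obtain
\begin{equation}\label{eq:step2}
\chi_n(\ell,\tau)\le e^{-2\lambda_n(\tau-t)}\chi_n(\ell+w,t)+\epsilon_t.
\end{equation}

\smallskip\noindent\textbf{Step 3: from a cube to another torus.}
Let $x$ attain $\chi_n(\ell+w,t)$. Build an initial state on $\Lambda_m$ by copying $x_{B_{\ell+2w}}$ onto the $w$-neighborhood of every cube of an $(\ell+w)$-grid. On each such cube, the time-$t$ marginal and the equilibrium marginal are within $e^{-cw}$, in total variation, of their counterparts on $B_{\ell+w}\subset\Lambda_n$. This follows from Lemma~\ref{lem:speed} and \eqref{eq:volumes}.

The densities are at most $2$ by Lemma~\ref{lem:cubes}(a), and $(a,b)\mapsto a^2/b$ is Lipschitz on $\{0\le a\le2b\}$. So each cube has $\chi^2$-distance at least $\chi_n(\ell+w,t)-Ce^{-cw}$. Lemma~\ref{lem:cubes}(c) on $\Lambda_m$ now yields
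\begin{equation}\label{eq:step3}
\frac{\chi_n(\ell+w,t)}{2|B_{\ell+w}|}\le(1+t^{-2})\sh_m(t)+C\epsilon_t.
\end{equation}

\smallskip\noindent\textbf{Step 4: the limit.}
Combining \eqref{eq:step1}--\eqref{eq:step3} gives
\[
\sh_n(t+s)\le(1+Ct^{-2})e^{-2\lambda s}\sh_m(t)+t^{-2}\sh_n(t)+C\epsilon_t.
\]
Let $\overline\alpha(t)$ and $\underline\alpha(t)$ be the supremum and infimum of $e^{2\lambda t}\sh_n(t)$ over $t$-large $n$. They are finite by \eqref{eq:finite-energy}. Every $(t+s)$-large $n$ is $t$-large, so
\begin{equation}\label{eq:recursion}
\overline\alpha(t+s)\le\underline\alpha(t)+Ct^{-2}(1+\overline\alpha(t))\qquad\text{for }s\in[1,2].
\end{equation}
Using $\underline\alpha\le\overline\alpha$ and iterating, we get $1+\overline\alpha(t')\le e^{C/t}(1+\overline\alpha(t))$ for all $t'\ge t+1$. Thus $\overline\alpha$ converges to some $\mathfrak a\in[0,\infty)$. By \eqref{eq:recursion}, $\underline\alpha$ has the same limit. For integer $t$, Proposition~\ref{prop:lower} bounds the left side of \eqref{eq:step3} below by $ce^{-2\lambda t}$. Hence $\mathfrak a>0$.
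\end{proof}

\subsection{Conclusion}
Put $\Psi(y):=\erf(\sqrt y/2)$. We use the classical normal approximation for product measures. Consider a triangular array of densities $h_i$ with respect to probability measures $\pi_i$. If $\max_i\|h_i-1\|_\infty\to0$ and $\sum_i\|h_i-1\|^2$ stays bounded, then
\begin{equation}\label{eq:LAN}
\Big\|\bigotimes_ih_i\pi_i-\bigotimes_i\pi_i\Big\|_\TV=\Psi\Big(\frac12\sum_i\|h_i-1\|^2\Big)+o(1).
\end{equation}
To check this, pass to a subsequence along which the sum tends to some $\varsigma^2$. By Taylor's formula and Lindeberg's theorem, $\sum_i\log h_i$ converges in law under $\bigotimes_i\pi_i$ to a normal variable $Z$ with mean $-\varsigma^2/2$ and variance $\varsigma^2$. The distance is the expectation of $(1-\prod_ih_i)_+$. It therefore tends to $\mathbb E(1-e^Z)_+=\erf(\varsigma/\sqrt8)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have seen that $\lambda\in(0,1)$. Fix $s\in\mathbb R$ and let $T:=t_\star+s$. Then $Ne^{-2\lambda T}=e^{-2\lambda s}$, and $n$ is eventually $T$-large. Proposition~\ref{prop:density} gives
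\begin{equation}\label{eq:entprofile}
\max_xH(x,t_\star+s)\longrightarrow\mathfrak ae^{-2\lambda s}.
\end{equation}

Fix $\delta\in(0,1)$ and take $t:=T-\delta$. Then $N\epsilon_t\to0$, and $\max_xH(x,t)$ is bounded. All errors below are uniform in $x$. Let $\tau$ and $S$ be given by Lemma~\ref{lem:corridors}, so that $H(x,\tau)-H_S(x,\tau)=o(1)$. This difference is the relative entropy of $\nu^x_\tau$ with respect to $h^x_{\tau,S}\,\mu$. By Pinsker's inequality, followed by Lemma~\ref{lem:cubes} and \eqref{eq:LAN},
\[
\|\nu^x_\tau-\mu\|_\TV=\|(\nu^x_\tau)_S-\mu_S\|_\TV+o(1)=\Psi(H(x,\tau))+o(1).
\]
We can find such a time $\tau$ in each of $[T-\delta,T]$ and $[T,T+\delta]$. By monotonicity in time,
\[
\Psi(H(x,T+\delta))-o(1)\le\|\nu^x_T-\mu\|_\TV\le\Psi(H(x,T-\delta))+o(1).
\]
Maximize over $x$, apply \eqref{eq:entprofile} at $s\pm\delta$, and let $\delta\downarrow0$. This gives $d_n(t_\star+s)\to\Psi(\mathfrak ae^{-2\lambda s})$. The limit is continuous and strictly decreasing from $1$ to $0$, so the formula for $\tmix(\varepsilon)$ follows.
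\end{proof}

\section{Optimality of the temperature range}\label{sec:opt}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Let $\beta\ge\beta_c$. We claim that $K^d\theta_K\ge\varepsilon_0$ for every $K\ge1$. Otherwise, by continuity, \eqref{eq:K} would hold for some $K$ at some $\beta'>\beta_c$. The proof of \eqref{eq:Peierls} uses no other assumption on the temperature. Apply it at $\beta'$ on a large torus, conditioned on color $1$ outside $B_{w-1}$. This gives $\theta_w\le4^de^{-\lfloor w/(8K)\rfloor}\to0$ at $\beta'$, a contradiction.

Let $r:=\lfloor n/3\rfloor$ and $t:=(r-1)/(15d)$. Start the chain from $\mu$ conditioned on color $1$ outside $B_{r-1}$. Under this law, the origin has color $1$ with probability $\frac1q+\frac{q-1}q\theta_r$. The law is stationary for the chain in which the marks outside $B_{r-1}$ are deleted. By Lemma~\ref{lem:speed}, deleting them changes $X_t(o)$ with probability at most $Ce^{-r}$. Hence, for large $n$,
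\[
d_n(t)\ge\tfrac{q-1}q\theta_r-Ce^{-r}\ge cn^{-d}.
\]
Since $d_n(k\,\tmix(1/4))\le2^{-k}$ for every integer $k\ge0$, we conclude that $t\le C\,\tmix(1/4)\log n$.
\end{proof}

\appendix
\section{Propagation, ratio mixing, and local relaxation}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:speed}]
Trace the dependence of $X_t(S)$ backward in time. It can leave $S^w$ only if there is a nearest-neighbor path in $S^w$, from $S$ to a site at distance $w$, whose sites ring at decreasing times in $[0,t]$. After its last visit to $S$, such a path has at least $w$ sites, the first of which lies in $\partial S$. The probability that such a path exists is at most
\[
|\partial S|\frac{(2dt)^w}{w!}\le|\partial S|\Big(\frac{2det}w\Big)^w\le|\partial S|e^{-w}.
\]
Take $Y_S$ to be the configuration on $S$ at time $t$ when the marks outside $S^w$ are deleted and the initial spins there are set to $1$.
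\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ratio}]
We may assume that $S$ and $S'$ are nonempty, so that $r\le n/2$. Let $F:=S\cup S'$ and $M:=\{v\in V:\dist(v,S)=\lfloor r/2\rfloor\}$. Let $\pi_{ab}$ be the law of $\sigma_M$ given $(\sigma_S,\sigma_{S'})=(a,b)$. We first show that
\begin{equation}\label{eq:WSM}
\|\pi_{ab}-\pi_{a'b'}\|_\TV\le\varepsilon:=|M|\,\theta_{\lfloor r/2\rfloor}.
\end{equation}
Couple the two conditional edge configurations with a sample $\omega$ of the random-cluster measure with $F$ wired. Reveal edges one at a time, using a common uniform variable for all three. Always choose an edge incident to the currently known $\omega$-cluster of $F$. By the description in Section~\ref{sec:ES} and the FKG inequality, both configurations remain below $\omega$.

When the cluster is exhausted, let $U$ be its complement in $V$. In all three configurations the edges leaving $U$ are closed. So in both conditional measures the spins on $U$ have law $\mu^U$, and we may take them equal. The probability that $M\not\subset U$ is at most $\varepsilon$, which proves \eqref{eq:WSM}.

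Since $M$ separates $S$ from $S'$, the joint law of $(\sigma_S,\sigma_M,\sigma_{S'})$ has the form $\Phi(a,m)\Phi'(m,b)$. Put $Z_{ab}:=\mu^V_{S\cup S'}(a,b)$. Then
\[
\sqrt{Z_{ab}Z_{a'b'}}\sum_m\sqrt{\pi_{ab}(m)\pi_{a'b'}(m)}=\sum_m\sqrt{\Phi(a,m)\Phi(a',m)\Phi'(m,b)\Phi'(m,b')}.
\]
The right side is symmetric in $b$ and $b'$. By \eqref{eq:WSM}, the sum on the left lies in $[1-\varepsilon,1]$. By \eqref{eq:DRT} and the assumption on $r$, we have $\varepsilon\le|S|(r+1)^d\theta_{\lfloor r/2\rfloor}\le e^{-cr}$. Hence
\[
(1-\varepsilon)^2Z_{ab'}Z_{a'b}\le Z_{ab}Z_{a'b'}\le(1-\varepsilon)^{-2}Z_{ab'}Z_{a'b}.
\]
Summing over $a'$ and $b'$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $g$ live on the ball $S$. Put $w:=\lceil t^{ad+2}\rceil$ and $p:=|S^w|\ge2$, and let $p'$ be the conjugate exponent. By \eqref{eq:finite-energy}, $\|g\|_\infty\le e^{C|S|}\|g\|_1$. Hence
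\[
\|g\|_{p'}\le\|g\|_1^{1/p'}\|g\|_\infty^{1/p}\le C\|g\|_1.
\]
For large $t$, Lemma~\ref{lem:speed} gives $\phi$ living on $S^w$ with $\|P_tg-\phi\|_\infty\le e^{-t}\|g\|_1$. By \eqref{eq:finite-energy} again, $\|\phi\|_\infty\le C\|\phi\|_p$. Therefore
\[
\|P_tg\|_\infty\le C\|P_tg\|_p+Ce^{-t}\|g\|_1.
\]
Let $s:=\frac\gamma4\log p=O_a(\log t)$. By Theorem~\ref{thm:LSI}, \eqref{eq:hyper} and duality, $P_s$ is a contraction from $L^{p'}$ to $L^2$ and from $L^2$ to $L^p$. Since $g$ has mean zero,
\[
\|P_tg\|_p\le e^{-\lambda_n(t-2s)}\|g\|_{p'}.
\]
The claim follows because $\lambda_n\le1$.
\end{proof}

\end{document}
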